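\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathbf M}
\newcommand{\x}{\mathbf x}
\newcommand{\s}{\mathbf s}
\newcommand{\uu}{\mathbf u}
\newcommand{\w}{\mathbf w}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\CR}{\operatorname{CR}}
\newcommand{\diam}{\operatorname{diam}}

\title{The Brownian sphere has only one local conformal structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the conformal structure which Liouville quantum gravity puts on the Brownian sphere is the only one that depends locally on the metric and is unchanged by dilations. No regularity is assumed of the competing structure. We deduce this from a purely metric characterization of SLE$_{8/3}$: under a first moment condition, any measure on simple loops that depends locally on the metric is the SLE$_{8/3}$ loop measure, up to a change in the distribution of the length. The main step is a converse to the welding theorem. Two independent Brownian disks can be glued into a Brownian sphere along an independent homeomorphism only if it preserves the Hausdorff measures of their boundaries.
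\end{abstract}

\section*{Introduction}

The Brownian sphere and the free Brownian disk are the random compact metric spaces that describe large random planar maps, without a boundary \cite{LG13,Mie} and with one \cite{BM,AlHS}. Their constructions provide more than a distance, and a recurring question is how much of the additional structure belongs to the metric. Le Gall \cite{LGvol} identified the volume measure of the sphere as a Hausdorff measure. Metz-Donnadieu \cite{MD} did the same for the length measure on the boundary of the disk. These two measures are therefore local functions of the metric.

The Brownian sphere $X$ also carries a conformal structure $J^*_X$. Miller and Sheffield \cite{MS} obtained it by identifying $X$ with a $\sqrt{8/3}$-Liouville quantum gravity (LQG) surface. Gwynne, Miller and Sheffield \cite{GMS} then recovered it from random walks on Voronoi tessellations, which is again a local procedure. These works construct one conformal structure. They do not say whether another local procedure could lead to a different one. We prove that it cannot.

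Let $\M$ be the infinite measure on Brownian spheres under which the volume has density $v^{-7/2}$. A \emph{local isometry} is a homeomorphism $\iota:U\to U'$ between open subsets of two spaces which preserves the volume, and preserves distances in a neighbourhood of each point. For Brownian spheres the first requirement follows from the second, by \cite{LGvol}. A \emph{conformal structure} on $X$ is a homeomorphism onto the Riemann sphere $\widehat\C$, given up to M\"obius maps and complex conjugation.

\begin{theorem}\label{thm:conf}
Let $X\mapsto J_X$ measurably assign a conformal structure to each sphere in a dilation-invariant set of full $\M$-measure. Assume that:
\begin{itemize}
\item[(i)] $J_X$ does not change when all distances are multiplied by a constant;
\item[(ii)] every local isometry between connected open subsets of two spheres of this set is conformal or anticonformal.
\end{itemize}
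Then $J_X=J^*_X$ for $\M$-almost every $X$.
\end{theorem}

The structure $J^*$ does satisfy (i) and (ii), see Lemma \ref{lem:conf}. Nothing is assumed about the homeomorphism relating $J$ to $J^*$. In particular it need not be quasiconformal, so there is no Beltrami coefficient to which one could apply a zero--one law. The theorem is a counterpart of the uniqueness of the LQG metric \cite{GMuniq}, where the conformal structure and the field are given and the metric is sought. We do require $J_X$ to be a function of $X$; structures involving additional randomness are not covered.

The proof goes through a classification of random loops. A \emph{loop rule} is a kernel $\nu$ assigning to each sphere $X$ a measure $\nu_X$ on its simple loops. It is \emph{local} if, for all $X,X'$ in some set of full measure and every local isometry $\iota:U\to U'$ between them,
\begin{equation}\label{eq:local}
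\iota_*\big(\one_{\{\eta\subset U\}}\,\nu_X(d\eta)\big)=\one_{\{\eta\subset U'\}}\,\nu_{X'}(d\eta).
\end{equation}
An example is the SLE$_{8/3}$ loop measure $W_X$ of Werner \cite{W}, defined using $J^*_X$. Ang, Holden and Sun \cite{AHSloop} proved that
\begin{equation}\label{eq:AHS}
\M(dX)\,W_X(d\eta)=\mathrm{const}\cdot\int_0^\infty \mathbf W_\ell(dX,d\eta)\,\ell^{-6}\,d\ell ,
\end{equation}
where $\mathbf W_\ell$ is the law of the conformal welding of two independent free Brownian disks of perimeter $\ell$, decorated by the interface.

\begin{theorem}\label{thm:loop}
Let $\nu$ be a local loop rule such that, for every $a>0$,
\begin{equation}\label{eq:moment}
\int\M(dX)\,\nu_X(\text{both sides of $\eta$ have volume at least } a)<\infty .
\end{equation}
Then $\M(dX)\nu_X(d\eta)=\int\mathbf W_\ell\,\rho(d\ell)$ for some measure $\rho$ on $(0,\infty)$. If moreover $\nu$ is invariant under dilations, then there is a constant $C$ such that $\nu_X=C\,W_X$ for almost every $X$.
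\end{theorem}

Werner \cite{W} characterized his measure by conformal invariance and restriction. In Theorem \ref{thm:loop} the hypotheses do not mention a conformal structure, and conformal invariance is a conclusion.

The heart of the matter is a property of the boundary measure studied in \cite{MD}. Let $\D_1,\D_2$ be disks of perimeters $\ell_1,\ell_2$, with periodic unit-speed boundary curves $\Gamma_1,\Gamma_2$. Let $\psi$ be an increasing homeomorphism of $\R$ with $\psi(0)=0$ and $\psi(t+\ell_1)=\psi(t)+\ell_2$. A sphere $X$ with a simple loop $\eta$ is a \emph{gluing of $\D_1$ and $\D_2$ along $\psi$} if there are homeomorphisms $\pi_1,\pi_2$ from the disks onto the two closed sides of $\eta$, which are local isometries in the interior and satisfy $\pi_1\circ\Gamma_1=\pi_2\circ\Gamma_2\circ\psi$.

\begin{theorem}\label{thm:glue}
Let $(X,\eta)$ be a random gluing of $\D_1$ and $\D_2$ along $\psi$. Assume that:
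\begin{itemize}
\item[(a)] the law of $(\psi,\D_1,\D_2)$ is absolutely continuous with respect to a law under which, given $(\ell_1,\ell_2,\psi)$, the curve-decorated disks are independent free Brownian disks;
\item[(b)] the law of $X$ is absolutely continuous with respect to $\M$.
\end{itemize}
Then almost surely $\ell_1=\ell_2$, $\psi$ is the identity, and $(X,\eta)$ is the conformal welding of $\D_1$ and $\D_2$.
\end{theorem}

This is a converse to the welding and gluing theorems of \cite{She,DMS,GMglue,AHSloop}, in which boundary lengths are matched from the outset. To prove it we magnify the gluing around a point where $\psi$ has a derivative $c$. In the limit we see a free field to which a jump of height proportional to $\log c$ has been added along an independent curve. On the other hand, around any point, however exceptional, a free field still looks like a free field at most scales. This forces $c=1$.

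Theorem \ref{thm:loop} follows once we know that the two sides of a local loop are independent Brownian disks given $\psi$. For this we prove a suitable spatial Markov property, in the line of those known for balls and hulls \cite{LGdisk,LGR} (see also \cite{MR}). The theorem of \cite{MD} is essential here, because it shows that $\psi$ can be read from an arbitrarily thin neighbourhood of the loop. For related rigidity results we refer to \cite{GMchar}, where non-simple SLE curves on LQG surfaces are characterized by a Markov property and their boundary length processes, and to \cite{MT} for quasisymmetric maps.

Section 1 collects the known results that we use. Section 2 proves the Markov property, and Section 3 contains three lemmas on the free field. Theorem \ref{thm:glue} is proved in Section 4, and Theorems \ref{thm:loop} and \ref{thm:conf} in Section 5.

\section{Preliminaries}

We begin with two deterministic lemmas, and then list the facts we need about Brownian surfaces, LQG and SLE. All functions and kernels are Borel and invariant under isometries. We use the word ``law'' for image measures, even infinite ones.

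\subsection{Local isometries}

Here all spaces are compact and geodesic, and carry a finite measure $\Vol$. We write $B(x,r)$ for an open ball and $A^r=\{d(\cdot,A)<r\}$. If $H\subset X$ is open and connected, $\widehat H$ is its completion for the intrinsic metric, equipped with the restriction of $\Vol$. We set $\partial H=\widehat H\setminus H$, and write $\pi:\widehat H\to\overline H$ for the $1$-Lipschitz extension of the identity.

\begin{lemma}\label{lem:ball}
Let $\iota:U\to U'$ be a local isometry and let $A$ be a compact set with $A^r\subset U$. Then $\iota(A^r)=\iota(A)^r$, and $d(\iota z,\iota A)=d(z,A)$ for $z\in A^r$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:ball}]
Since $\iota$ preserves lengths, $d(\iota z,\iota A)\le d(z,A)$ on $A^r$. Conversely, take a path of length $r'<r$ started in $\iota(A)$. As long as it stays in $U'$, its preimage stays in the compact set $\{d(\cdot,A)\le r'\}\subset U$. Hence it never leaves $U'$, and it is the image of a path of length $r'$ started in $A$.
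\end{proof}

Convergence of spaces is in the Gromov--Hausdorff--Prohorov sense, together with any marked points, closed sets and curves. We realize it inside a common compact space.

\begin{lemma}\label{lem:limit}
Let $(X_n,C_n)\to(X,C)$ and $(X'_n,C'_n)\to(X',C')$, where the marked sets are closed and nonempty. Let $\iota_n:X_n\setminus C_n\to X_n'\setminus C_n'$ be local isometries. Along a subsequence, there is a local isometry $\iota:X\setminus C\to X'\setminus C'$ such that $\iota_n(z_n)\to\iota(z)$ whenever $z_n\to z\notin C$. If the $\iota_n$ extend to $1$-Lipschitz maps on $X_n$, we may also assume that these converge to a $1$-Lipschitz extension of $\iota$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
Let $R$ be a subsequential Hausdorff limit of the closures of the graphs of the $\iota_n$. By Lemma \ref{lem:ball}, applied to $\iota_n$ and to its inverse, any two pairs $(z,z'),(w,w')\in R$ satisfy $d(z,C)=d(z',C')$, and $d(z,w)=d(z',w')$ as soon as one of these two numbers is less than $d(z,C)$. Every point outside $C$, or outside $C'$, occurs in some pair. So, off $C$, the set $R$ is the graph of a locally distance-preserving homeomorphism onto $X'\setminus C'$. A subsequential limit of the measures $(\mathrm{id},\iota_n)_*\Vol$ is carried by $R$, and its marginals agree with the volumes off $C$ and $C'$. Thus $\iota$ preserves the volume. The last assertion is the Arzel\`a--Ascoli theorem.
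\end{proof}

\subsection{Brownian surfaces}

A dilation by $\lambda$ multiplies distances by $\lambda$, boundary lengths by $\lambda^2$ and volumes by $\lambda^4$. It maps $\M$ to $\lambda^{10}\M$. Let $\PP_\ell$ be the law of the free Brownian disk $(\D,\Gamma)$ of perimeter $\ell$, where $\Gamma:\R\to\partial\D$ is the $\ell$-periodic boundary curve. Its pointed version is the probability measure $\PP^\bullet_\ell=\ell^{-2}\,\PP_\ell(d\D)\Vol(dy)$.

\medskip\noindent
(B1) The disk is the completion of its interior for the intrinsic metric \cite{BM,LGdisk}. The law $\PP_\ell$ is invariant under $\Gamma\mapsto\Gamma(s\pm\cdot)$, as is seen from its discrete approximations. Under $\PP_1$ the volume has density $(2\pi)^{-1/2}v^{-5/2}e^{-1/(2v)}$, and $t\mapsto d(\Gamma(0),\Gamma(t))/\sqrt3$ is a five-dimensional Bessel bridge \cite{LGpoint}. Hence, for fixed $a,r>0$,
\begin{equation}\label{eq:tails}
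\PP_\ell(\Vol>a)\asymp \ell^3\wedge1,\qquad \PP_\ell(\diam\partial\D>r)=O(\ell^4).
\end{equation}

\noindent
(B2) There is a constant $\kappa$ such that, $\PP_\ell$-almost surely, the image under $\Gamma$ of Lebesgue measure on $[0,\ell]$ is $\kappa$ times the Hausdorff measure of $\partial\D$ with gauge $s^2\log\log(1/s)$ \cite{MD}. We call this multiple of the Hausdorff measure the \emph{length measure}. A \emph{boundary curve} is a parametrization of the boundary with unit speed for this measure.

\medskip\noindent
(B3) The law of the Brownian half-plane is invariant under dilations. It can be coupled with the disk so that, with probability arbitrarily close to $1$, some neighbourhoods of the two roots agree as measured metric spaces with boundary curves \cite[Section 4.2]{GMhp}.

\medskip\noindent
(B4) We use triangulations in which loops and multiple edges are allowed. We view them as metric graphs with edges of length $\sqrt{3/(2n)}$, and give mass $3/(4n^2)$ to each inner vertex. Let $\M_n$ give each rooted triangulation of the sphere the weight $c_0n^5(12\sqrt3)^{-\#\mathrm{vertices}}/\#\mathrm{edges}$. The number of rooted triangulations with $N$ vertices is asymptotic to a constant times $(12\sqrt3)^NN^{-5/2}$. By the convergence of uniform triangulations (\cite{LG13}, and \cite{ABA} for the version with measures), for a suitable $c_0$ and all $a>0$,
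\begin{equation}\label{eq:discrete}
\Vol^2\one_{\{\Vol>a\}}\,\M_n\longrightarrow \Vol^2\one_{\{\Vol>a\}}\,\M
\end{equation}
weakly, and the limit is a finite measure. A \emph{pointed Boltzmann triangulation of the $p$-gon} has a simple boundary of length $p$ and a marked inner vertex, and has probability proportional to $(12\sqrt3)^{-\#\mathrm{vertices}}$. If $p/n\to\ell\in(0,\infty)$, it converges in law to $\PP^\bullet_\ell$, together with its boundary curve run at $n$ edges per unit of time (\cite{AlHS}; see \cite{LGR} for the pointed form).

\subsection{Liouville quantum gravity}

Let $\gamma=\sqrt{8/3}$ and $Q=2/\gamma+\gamma/2$. The \emph{GFF} is the whole-plane Gaussian free field with mean zero on the unit circle. The \emph{reference field} is the GFF plus an independent standard Gaussian constant. A random distribution is \emph{GFF-like} on an open set if, on every relatively compact disc of this set, its law is absolutely continuous with respect to that of the reference field.

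\medskip\noindent
(Q1) A GFF-like field $\phi$ locally determines a measure $\mu_\phi$ and a length metric $D_\phi$. The metric is locally bi-H\"older with respect to the Euclidean one. Adding a constant $q$ to $\phi$ is a dilation by $e^{\gamma q/4}$, and a conformal change of coordinates $g$ replaces $\phi$ by $\phi\circ g+Q\log|g'|$. See \cite{MS,DFGPS,GMS}.

\medskip\noindent
(Q2) With suitable normalizations, the Brownian sphere, disk and half-plane are the quantum sphere, the quantum disk and the weight-$2$ quantum wedge, including their volume and length measures (\cite{MS}; see also \cite{GMglue,GMS}). This defines $J^*$ on all three. Suppose that the law of $X$ is absolutely continuous with respect to $\M$. Embed $X$ conformally in $\widehat\C$ and compose with an independent M\"obius map having a density with respect to Haar measure. The resulting field is GFF-like on $\C$, by \cite[Theorem 1.2]{AHSint}.

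\medskip\noindent
(Q3) We represent a half-plane as a quadruple $\w=(\phi,D,\mu,\Gamma)$ on the closed upper half-plane, in the circle average embedding. Here $D$ induces the Euclidean topology, $\mu$ is locally finite with infinite total mass, and $\Gamma$ is an increasing homeomorphism of $\R$ fixing $0$. Let $\sigma(q)$ be the first $s$ at which the average of $\phi$ on the semicircle of radius $e^{-s}$ equals $Qs-q$. Then $\sigma(0)=0$, and $\sigma(1)$ is integrable. Let $\w^q$ be obtained by magnifying the coordinates by $e^{\sigma(q)}$ and adding $q$ to the field. Then $\w^q$ has the same law as $\w$ \cite[Section 4.2]{DMS}, and $\sigma(q+1)-\sigma(q)$ is the value of $\sigma(1)$ for $\w^q$.

\medskip\noindent
(Q4) Let $\tilde\phi$ be the field of a weight-$4$ quantum cone; in the unit disc it is a GFF minus $\frac\gamma2\log|\cdot|$. Let $\tilde\eta$ be an independent two-sided whole-plane SLE$_{8/3}$, which is a Jordan curve through $0$ and $\infty$. The two sides of $\tilde\eta$ are independent weight-$2$ wedges, and their boundary lengths agree along $\tilde\eta$ \cite[Theorems 1.2 and 1.5]{DMS}.

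\medskip
The following consequence of \cite{GMS} is close to \cite[Theorem 12.3]{HWWM}, where the same averaging over intensities is used.

\begin{lemma}\label{lem:conf}
There is a dilation-invariant set of surfaces, of full measure for $\M$, for every $\PP_\ell$ and for the half-plane, with the following property. Every local isometry between connected open subsets of the interiors of two such surfaces is conformal or anticonformal for $J^*$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:conf}]
Consider the random walk on the Voronoi cells of a Poisson process of intensity $e^t\Vol$. By \cite[Theorem 1.1]{GMS}, as $t\to\infty$ its conditional law given the surface converges in probability to that of Brownian motion for $J^*$, modulo time change and locally uniformly in the starting point. Let $\mathrm{err}(t)\in[0,1]$ measure the error. Then $T^{-1}\int_0^T\mathrm{err}(t)\,dt\to0$ almost surely along a deterministic sequence of values of $T$. We take the same sequence for the unit-volume sphere, the unit-perimeter disk and the half-plane. A dilation only shifts $t$, so this property passes to all dilates. It defines our set.

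For two surfaces in the set, both errors tend to $0$ along a common sequence $t\to\infty$. A local isometry $\iota:U\to U'$ couples the Poisson processes. Since the cells become small, with probability tending to $1$ it also couples the walks until they leave a given compact subset of $U$. Thus $\iota$ maps Brownian motion to time-changed Brownian motion, and so preserves harmonic functions. In conformal charts both $\iota$ and its square are harmonic, which gives $\partial\iota\cdot\bar\partial\iota=0$ and proves the lemma.
\end{proof}

\subsection{The SLE$_{8/3}$ loop}

(S1) Werner's measure $W$ on simple loops of $\widehat\C$ has the following properties \cite{W}. Every conformal or anticonformal map between two domains, of any connectivity, maps the restriction of $W$ to the first onto its restriction to the second. With a suitable normalization, for bounded Jordan domains $z\in D'\subset D$,
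\begin{equation}\label{eq:werner}
W(\eta\text{ surrounds }z,\ \eta\subset D,\ \eta\not\subset D')=\log\frac{\CR(z,D)}{\CR(z,D')},
\end{equation}
where $\CR$ is the conformal radius. By Lemma \ref{lem:conf} the rule $W_X$ is local. It satisfies \eqref{eq:moment} by \eqref{eq:AHS} and \eqref{eq:tails}.

\medskip\noindent
(S2) Let $\eta$ be a loop sampled from $W$, or the curve in (Q4). It has Hausdorff dimension less than $2$. Apart from finitely many points, it is locally contained in the boundary of a H\"older domain \cite{RS}, and so is removable for continuous $W^{1,2}$ functions \cite{JS}. A bounded injective holomorphic function has finite Dirichlet integral. Consequently, a continuous map from an open set $U$ to $\widehat\C$ which is injective and holomorphic on $U\setminus\eta$ is holomorphic on $U$.

\section{The complement of a local domain}

Let $m\in\{0,3\}$. A \emph{domain rule} is a kernel $\Lambda_X(dK,d\uu)$, where $K\subset X$ is a closed Jordan domain and $\uu$ consists of $m$ distinct points of its frontier. Locality is defined as in \eqref{eq:local}, with $K$ in place of $\eta$ and the marks transported by $\iota$. We write $H=X\setminus K$. A domain rule is \emph{tame} if it is a countable sum of local rules $\Lambda$, each of which satisfies
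\begin{equation}\label{eq:tame}
\int\M(dX)\,\Lambda_X(\Vol(H)>a)<\infty\qquad\text{for all }a>0.
\end{equation}

\begin{proposition}\label{prop:markov}
Let $\Lambda$ be tame. Under $\M(dX)\Lambda_X$, the law of $\widehat H$ is of the form $\int\PP_\ell\,\rho(d\ell)$, with the boundary curve forgotten, and $\pi:\widehat H\to\overline H$ is almost everywhere a homeomorphism. If $m=3$, let $\Gamma^{\uu}$ be the boundary curve that starts from $u_1$ and visits $u_2$ before $u_3$. Then $(\widehat H,\Gamma^{\uu})$ has law $\int\PP_\ell\,\rho(d\ell)$.
\end{proposition}

As for local sets of the free field \cite{SS}, we approximate $K$ from the outside. There is no grid on $X$, so we use balls with random centres. Fix $\eps>0$ and $k>m$. For $\x\in X^k$, put $O=\bigcup_iB(x_i,2\eps)$. We say that $\x$ is \emph{linked} if the graph joining $i$ and $j$ when $d(x_i,x_j)<2\eps$ is connected. The \emph{holes} of $\x$ are the components of $X\setminus\overline O$. Define
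\[
\mathbf N=\M(dX)\,\Vol^{\otimes k}(d\x)\,\one_{\{\x\text{ linked}\}}\sum_{H\text{ hole of }\x}\delta_H .
\]
A function $G(X,\x,v)\ge0$, with $v\in\R$, is \emph{local} if $G(X,\x,v)=G(X',\x',v)$ whenever $X,X'$ lie in a fixed set of full measure and some local isometry $O\to O'$ maps $\x$ to $\x'$. A \emph{Brownian mixture} is a measure of the form $\int\delta_{\s}\otimes\PP_\ell\;\rho(d\ell,d\s)$, with $\s\in[0,\ell]^m$.

\begin{lemma}\label{lem:balls}
Under $\mathbf N$ one can choose at random, given $(X,\x,H)$, a boundary curve $\Gamma$ of $\widehat H$ and times $\s=(s_i)_{i\le m}$ with $d(x_i,\pi\Gamma(s_i))\le d(x_i,H)$, in such a way that the following holds. For every local $G$, the law of $(\s,\widehat H,\Gamma)$ under $G(X,\x,\Vol(X\setminus H))\cdot\mathbf N$ is a Brownian mixture.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:balls}]
We may restrict $\mathbf N$ to $\{a<\Vol(O)<b\}$, where $0<a<b$ are not atoms of the law of $\Vol(O)$, since countably many disjoint events of this form carry $\mathbf N$. Let $\mathbf N^\bullet$ be this restriction multiplied by $\one_H(y)\Vol(dy)$.

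\emph{The discrete picture.} Take $(T,\x,y)$ under $\M_n(dT)\Vol^{\otimes(k+1)}$, with $\x$ linked and $a<\Vol(O)<b$. Let $\mathfrak a$ be the connected submap formed by the edges of all faces incident to a vertex of $O$. Restrict further to $y\notin\mathfrak a$, and call the resulting measure $\mathbf N_n^\bullet$. Each ball $B(x_i,2\eps)$ has volume less than $b$. Integrating along a spanning tree of the graph of $\x$, we see that the mass of the admissible $(\x,y)$, given $T$, is at most a constant times $\Vol(T)^2\one_{\{\Vol(T)>a\}}$. By scaling, the distance between two volume-typical points is $\M$-almost never equal to $2\eps$. Our restrictions are therefore almost everywhere continuous, and \eqref{eq:discrete} shows that $\mathbf N_n^\bullet$ converges weakly to the finite measure $\mathbf N^\bullet$.

Let $p$ be the degree of the face of $\mathfrak a$ that contains $y$, and let $H_n$ be the part of $T$ inside this open face. Cutting along the contour of the face gives a pointed triangulation $Y_n$ of the $p$-gon. It comes with a $1$-Lipschitz map $\pi_n:Y_n\to T$, which is a local isometry from $Y_n\setminus\partial Y_n$ onto $H_n$. No vertex of the contour is in $O$. So replacing $Y_n$ by any pointed triangulation of the $p$-gon changes neither $O$ nor $\mathfrak a$.

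Re-root $T$ at a uniform oriented edge leaving $x_1$. Its weight is then proportional to $(12\sqrt3)^{-\#\mathrm{vertices}}/\deg(x_1)$, which factorizes. Thus, given the marked map $T\setminus H_n$ with its distinguished face, $Y_n$ is a pointed Boltzmann triangulation. Here we start its boundary curve at a corner chosen as a function of $T\setminus H_n$. Let $s_i$ be the first time at which this curve is at minimal distance from $x_i$. This too is a function of $T\setminus H_n$. Finally, let $T'$ be obtained by replacing $Y_n$ by a conditionally independent copy $Y_n'$. The joint law is symmetric in the primed and unprimed objects.

\emph{Passage to the limit.} The volume of $Y_n$ lies between that of $T$ and that of a ball about $y$ of radius $d(y,O)-o(1)$, so it is tight in $(0,\infty)$. By (B4), so is $(n/p)^2\Vol(Y_n)$. Hence $p/n$ is tight in $(0,\infty)$, and all the objects above are jointly tight, including the graph of $\pi_n$. Let $\mathbf Q$ be a subsequential limit, and denote the limits of $T,T',Y_n,Y_n',p/n$ by $X,X',Y,Y',\ell$. The measure $\mathbf Q$ is symmetric. Given $\ell$, $\s$ and the unprimed objects, $Y'$ has law $\PP_\ell^\bullet$.

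We use the Skorokhod representation and Lemma \ref{lem:limit}. Let $C$ be a limit of the sets $T\setminus H_n$. The limit of $\pi_n$ is a local isometry from the interior of $Y$ onto $X\setminus C$. This set is connected, contains $y$ and avoids $\overline O$, so it lies in the hole $H$ of $y$. Conversely, any $z\in H$ is joined to $y$ by a path at positive distance from $\overline O$. Approximating this path shows that $H_n$ eventually contains a ball of fixed radius about a point close to $z$, so $z\notin C$. Thus $X\setminus C=H$, and $Y=\widehat H$ by (B1). The inequality $d(x_i,\pi\Gamma(s_i))\le d(x_i,H)$ follows from the choice of $s_i$.

Next apply Lemma \ref{lem:limit} to the identity map between the copies of $O$ in $T$ and $T'$. Together with Lemma \ref{lem:ball}, it gives a local isometry $O\to O'$ mapping $\x$ to $\x'$. Also $v:=\Vol(X)-\Vol(Y)=\Vol(X')-\Vol(Y')$. For $F\ge0$, symmetry and then locality give
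\[
\mathbf Q[G(X,\x,v)F(\s,Y)]=\mathbf Q[G(X',\x',v)F(\s,Y')]=\mathbf Q\big[G(X,\x,v)\,\PP^\bullet_\ell[F(\s,\cdot)]\big].
\]
Choose $(\Gamma,\s)$ according to its conditional law under $\mathbf Q$ given $(X,\x,H)$. Replacing $F$ by $F/\Vol(Y)$ removes the point $y$ and proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:markov}]
We may assume that $\Lambda$ itself is local and satisfies \eqref{eq:tame}. Write $\mathbf P=\M(dX)\Lambda_X$. Given $(X,K,\uu)$, sample $x_1,\dots,x_k$ independently, with $x_i$ uniform for $\Vol$ on $V_i$, where $V_i=B(u_i,\eps)$ for $i\le m$ and $V_i=K^\eps$ for $i>m$. On the event $E=\{K\subset\bigcup_i B(x_i,\eps)\}$, the sequence $\x$ is linked and $K^\eps\subset O\subset K^{3\eps}$. In particular all holes lie in $H$.

Let $\mathbf P_n$ be obtained by restricting to $E$ and summing over the holes $H_n$ such that $\Vol(H\setminus H_n)<1/n$. There is at most one such hole when $\Vol(H)>2/n$. Each compact connected subset of $H$ lies in a single hole once $\eps$ is small. We can therefore choose $\eps=\eps_n\to0$, and then $k=k_n$, so that outside a set of mass $1/n$, if $\Vol(H)>1/n$ then $E$ holds and $H_n$ exists.

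Fix $a>0$. Under $\mathbf P_n$ restricted to $\{\Vol(H_n)>a\}$, the law of $(X,K,\uu)$ converges in total variation to $\mathbf P$ restricted to $\{\Vol(H)>a\}$. Moreover $X\setminus H_n\to K$ and $\overline{H_n}\to\overline H$ in measure, for the Hausdorff distance.

The law of $(X,\x,H_n)$ under $\mathbf P_n$ has density $G(X,\x,\Vol(X\setminus H_n))$ with respect to $\mathbf N$, where
\[
G(X,\x,v)=\int\Lambda_X(dK,d\uu)\,\one_E\,\one_{\{v<\Vol(K)+1/n\}}\prod_{i=1}^k\frac{\one_{\{x_i\in V_i\}}}{\Vol(V_i)} .
\]
Only sets with $K^\eps\subset O$ contribute. So $G$ is local, by Lemma \ref{lem:ball} and the locality of $\Lambda$. By Lemma \ref{lem:balls}, the law of $(\s,\widehat H_n,\Gamma)$ is a Brownian mixture. Let $\rho_n$ be the law of its perimeter. For $b>2/n$,
\[
\int\PP_\ell(\Vol>b)\,\rho_n(d\ell)\le\mathbf P(\Vol(H)>b).
\]
Taking $b$ large shows that $\rho_n([\sqrt b,\infty))$ is small, uniformly in $n$. Taking $b=1$ and using \eqref{eq:tails} gives, for fixed $r>0$ and $n>2$,
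\[
\mathbf P_n(\ell<\delta,\ \diam\partial H_n>r)\le C\int_0^\delta\ell^4\rho_n(d\ell)\le C'\delta\qquad(\delta<1).
\]
The frontier of $H_n$ comes close to every point of the frontier of $H$, so $\diam\partial H_n$ is bounded away from $0$ in measure. It follows that $\ell$ is tight in $(0,\infty)$ on $\{\Vol(H_n)>a\}$.

On this event, take a subsequential limit $(X,K,\uu,\s,Y,\Gamma)$ in law. The law of $(\s,Y,\Gamma)$ is a Brownian mixture restricted to $\{\Vol>a\}$. Lemma \ref{lem:limit} and (B1) identify $Y$ with $\widehat H$. We also get $\pi\Gamma(s_i)=u_i$, because $d(x_i,H_n)\le\eps+d(u_i,H_n)\to0$. By Lemma \ref{lem:conf}, $\pi$ is conformal or anticonformal in the interior. Since $H$ is a Jordan domain, $\pi$ is a homeomorphism by Carath\'eodory's theorem.

If $m=3$, then $\Gamma^{\uu}=\Gamma(s_1\pm\cdot)$, with a sign determined by $(\ell,\s)$. By (B1), the law of $(\widehat H,\Gamma^{\uu})$ on $\{\Vol>a\}$ is the restriction of some $\int\PP_\ell\,\rho(d\ell)$. The same holds for $\widehat H$ if $m=0$. As $\ell$ is a function of the disk by (B2), the measure $\rho$ does not depend on $a$. Let $a\to0$.
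\end{proof}

\section{Some properties of the free field}

The first lemma says that no point of a free field is atypical at most scales. Let $A_R=\{1/R<|w|<R\}$, and write $\phi_r(z)$ for the average of $\phi$ on the circle of radius $r$ about $z$.

\begin{lemma}\label{lem:scales}
Let $\phi$ be GFF-like on $\C$, and let $z$ be a random point depending on $\phi$ in any way. Let $z_n$ be a nearest point to $z$ in $e^{-3n}\mathbb Z^2$, and let $j_n$ be independent of $(\phi,z)$ and uniform on $\{n,\dots,2n-1\}$. Set
\[
\phi^{(n)}=\phi(z_n+e^{-j_n}\,\cdot\,)-\phi_{e^{-j_n}}(z_n).
\]
Let $\omega$ be a measurable function of the restriction of a field to some $A_R$, with values in a Polish space. Then $\omega(\phi^{(n)})$ is tight, and each limiting law is absolutely continuous with respect to the law of $\omega(\mathrm{GFF})$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:scales}]
Fix $\delta>0$. We use the near-independence of the GFF across concentric annuli \cite[Lemma 3.1]{GMloc}, applied to each residue class of $j$ modulo a large integer. It gives $p>0$ with the following property. Let $E$ be an event for the field on $A_R$ whose probability under the GFF is at most $p$. If $\phi$ is the GFF and $w\in\C$ is fixed, the probability that $\phi(w+e^{-j}\cdot)-\phi_{e^{-j}}(w)\in E$ for more than $\delta n$ values of $j\in[n,2n)$ is $O(e^{-7n})$.

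A bounded set contains $O(e^{6n})$ points of the grid. By the Borel--Cantelli lemma, almost surely none of them is exceptional in this sense when $n$ is large. This statement passes to GFF-like fields, and so $\limsup_n P(\phi^{(n)}\in E)\le\delta$. Tightness follows by taking for $E$ the event that $\omega$ lies outside a large compact set. Absolute continuity follows by taking the event that $\omega$ lies in an open set of small probability containing a given null set.
\end{proof}

\begin{lemma}\label{lem:ident}
Let $\phi$ and $\tilde\phi$ be GFF-like on a disc $B$. Let $Z$ be a random closed set of Hausdorff dimension less than $2$, and let $f$ be a random bounded function which is locally constant off $Z$. If $\mu_\phi=e^{\gamma f}\mu_{\tilde\phi}$ on $B\setminus Z$, then $\phi=\tilde\phi+f$ on $B$ almost surely.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:ident}]
By \cite{BSS}, a free field plus a random continuous function is determined by its measure. So for each rational disc $B'\Subset B$, the restriction of $\phi-\gamma^{-1}\log\mu_\phi(B')$ to $B'$ is almost surely a fixed measurable function of the restriction of $\mu_\phi/\mu_\phi(B')$. By absolute continuity, the same function serves for all GFF-like fields. Hence $\phi-\tilde\phi-f$ vanishes on every such disc that avoids $Z$. This distribution is locally in $H^{-s}$ for every $s>0$. For $0<s<1$, a compact set of dimension less than $2-2s$ supports no nonzero element of $H^{-s}(\R^2)$ \cite{AH}. The lemma follows.
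\end{proof}

The last lemma shows that a jump along an independent curve can always be detected, even if the curve is not given.

\begin{lemma}\label{lem:jump}
Let $B$ be a disc and let $f=a\one_V$, where $a\ne0$ and $V$ are random, and both $B\cap V$ and $B\setminus V$ have interior points. Assume that the law of $(\phi|_B,f)$ is absolutely continuous with respect to a law under which $\phi$ is the reference field and is independent of $f$. Then $\phi+f$ is not GFF-like on $B$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:jump}]
Choose a disc $B'\Subset B$ in which, with positive probability, both sets have interior points. Let $\chi\in C_c^\infty(B)$ equal $1$ on $B'$. View $B$ as a subset of a flat square torus, and define in terms of Fourier coefficients the quadratic form
\[
\mathcal E_N(F)=\sum_{|k|\le N}|k|\,|\widehat F(k)|^2 .
\]
Suppose first that $\phi$ is the reference field and is independent of $f$. The covariance of the coefficients of $\chi\phi$ is bounded, as a quadratic form, by the diagonal matrix with entries $C(1+|k|)^{-2}$. The variance of the squared norm of a centred Gaussian vector is twice the squared Hilbert--Schmidt norm of its covariance. Hence
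\[
\operatorname{Var}\mathcal E_N(\chi\phi)\le C\sum_{0<|k|\le N}|k|^{-2}\le C\log N .
\]
Let $e_N$ be the mean of $\mathcal E_N(\chi\phi)$. Along the sequence $N_j=\exp(2^j)$, Chebyshev's inequality and the Borel--Cantelli lemma give
\begin{equation}\label{eq:QV}
\mathcal E_{N_j}(\chi\phi)-e_{N_j}=o(\log N_j)\quad\text{almost surely.}
\end{equation}
Every GFF-like field therefore satisfies \eqref{eq:QV}. Put $F=\chi f$. Given $f$, the cross term in $\mathcal E_N(\chi\phi+F)$ is centred, with variance at most $C\|F\|_2^2$. So almost surely
\[
\mathcal E_{N_j}(\chi\phi+F)-e_{N_j}=\mathcal E_{N_j}(F)+o(\log N_j),
\]
and this remains true under the hypothesis of the lemma. Since $\mathcal E_N$ increases with $N$, it suffices to show that $\mathcal E_N(F)$ is not $o(\log N)$ on our event of positive probability.

Take a small disc in $B'\cap V$ which has a translate in $B'\setminus V$, and let $e$ be the unit vector in the direction of the translation. Go from one disc to the other in $O(1/t)$ steps of size $te$. At some step $F$ changes by $|a|$. Integrating over the starting point gives $\|F(\cdot+te)-F\|_2^2\ge c_1t$ for small $t$, with $c_1>0$. Therefore
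\begin{align*}
c_1\log N-O(1)&\le\int_{1/N}^1\|F(\cdot+te)-F\|_2^2\,\frac{dt}{t^2}\\
&\le C\sum_k(|k|\wedge N)|\widehat F(k)|^2=CN\int_N^\infty\mathcal E_M(F)\,\frac{dM}{M^2}.
\end{align*}
If $\mathcal E_M(F)$ were $o(\log M)$, the right-hand side would be $o(\log N)$, which is impossible.
\end{proof}

\section{Rigidity of the gluing}

\begin{proposition}\label{prop:derivative}
Under the hypotheses of Theorem \ref{thm:glue}, almost surely, if $\psi$ has a finite derivative at $0$ then this derivative equals $1$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{prop:derivative}]
Hypotheses (a) and (b) survive conditioning on an event of positive probability. Arguing by contradiction, we may thus assume that $c=\psi'(0)$ exists and belongs to $[0,\infty)\setminus\{1\}$ almost surely.

Embed $X$ in $\widehat\C$ with a GFF-like field $\phi$, as in (Q2), and let $z=\pi_1\Gamma_1(0)\in\C$. Couple each disk with a half-plane, as in (B3). We represent these half-planes as $\w_k=(\phi_k,D_k,\mu_k,\Gamma_k)$ on $\overline\Pi_k$, where $\Pi_1$ and $\Pi_2$ are the upper and lower half-planes. Let $\sigma_k$ be their passage times from (Q3). After a further conditioning, we may assume that both couplings succeed and that
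\begin{equation}\label{eq:dom}
\text{the law of }(\w_1,\w_2,c)\text{ is at most a constant times }P_0,
\end{equation}
where under $P_0$ the three coordinates are independent and the first two are Brownian half-planes.

The maps $\pi_k$ give embeddings $f_k$ of a neighbourhood of $0$ in $\overline\Pi_k$ into $\C$. They are $1$-Lipschitz from $D_k$ to the metric of $X$. In the interior they are local isometries with disjoint images. For small $|t|$ they satisfy
\begin{equation}\label{eq:match}
f_1(\Gamma_1(t))=f_2(\Gamma_2(\psi(t))).
\end{equation}
Since $\psi$ is increasing, $f_1$ and $f_2$ have the same orientation. By Lemma \ref{lem:conf} we may assume, conjugating the embedding of $X$ if necessary, that both are holomorphic in the interior.

\medskip\noindent\emph{Step 1: a scale that is typical both for the sphere and for the half-planes.}
For $s$ larger than some random $s_0$, set $\theta(s)=-\log|f_1(\mathrm ie^{-s})-z|$. The map $f_1$ is univalent, and omits $z$, on the disc of radius $e^{-s}$ about $\mathrm ie^{-s}$. So Koebe's theorem gives $|\theta'|\le4$. Also $\theta(s)\to\infty$ as $s\to\infty$.

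Let $\tau_n$ be independent of everything else and uniform on $[n,2n)$, and put $j_n=\lfloor\tau_n\rfloor$. Let $S_n$ be the first $s\ge s_0$ with $\theta(s)=\tau_n$, and let $q_n$ be the integer such that $\sigma_1(q_n)\le S_n<\sigma_1(q_n+1)$. These are well defined with probability tending to $1$, and $q_n\to\infty$ in probability.

By (Q3) and \eqref{eq:dom}, the variables $e^{\gamma q/4}D_1(0,\mathrm ie^{-\sigma_1(q)})$ are tight. The H\"older bound of (Q1) then gives a constant $C_1$ such that $\theta(\sigma_1(C_1n))\ge2n$ with probability tending to $1$. Hence $P(q_n\le C_1n)\to1$. Since $\theta$ is $4$-Lipschitz, the conditional probability that $q_n=q$, given everything except $\tau_n$, is at most $4(\sigma_1(q+1)-\sigma_1(q))/n$. Summing over $q\le C_1n$ and using (Q3) and \eqref{eq:dom}, we obtain, uniformly over Borel sets $E$,
\begin{equation}\label{eq:stationary}
P\big((\w_1^{q_n},\w_2^{q_n},c)\in E\big)\le C\int_E\sigma_1(1)\,dP_0+o(1).
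\end{equation}
So these triples are tight, and their limiting laws are absolutely continuous with respect to $P_0$. By \eqref{eq:stationary} again, the points $w_n=\mathrm ie^{\sigma_1(q_n)-S_n}$ are tight in $\Pi_1$.

Let $z_n$ and $\phi^{(n)}$ be as in Lemma \ref{lem:scales}. Together with $\phi^{(n)}$ we record:
\begin{itemize}
\item its measure on $\C^*=\C\setminus\{0\}$;
\item the distance $\Delta_n(A)\in(0,\infty)$ across each rational round annulus $A\Subset\C^*$;
\item the diameter $\Delta_n^*\in(0,\infty)$ of $\{1/4\le|w|\le2\}$ for the intrinsic metric of $A_8$.
\end{itemize}
Lemma \ref{lem:scales} applies to these data on each $A_R$.

Pass to a subsequence and use the Skorokhod representation, so that all these objects converge almost surely. From now on $(\w_1,\w_2,c)$ denotes the limiting triple; we still have $c\ne1$. The $\Delta_n(A)$ and $\Delta_n^*$ have limits in $(0,\infty)$. The measures converge to $\mu_{\phi_\infty}$, where the law of $\phi_\infty$ on each $A_R$ is absolutely continuous with respect to that of the GFF. We may also assume that $q_n$ and $\sigma_k(q_n)$ tend to infinity, that the domains of the maps below exhaust $\overline\Pi_k$, and that
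\[
e^{\gamma q_n/2}\psi(e^{-\gamma q_n/2}t)\longrightarrow ct\quad\text{locally uniformly in }t.
\]

\noindent\emph{Step 2: convergence of the embeddings.}
Let
\[
g_{k,n}(w)=e^{j_n}\big(f_k(e^{-\sigma_k(q_n)}w)-z_n\big).
\]
Then $g_{k,n}(0)\to0$, and all limit points of $|g_{1,n}(w_n)|$ lie in $[1/e,1]$. Dilate $X$ by $e^{\gamma q_n/4}$ and use the coordinate $e^{j_n}(\cdot-z_n)$. Its metric and measure become $\lambda_nD_{\phi^{(n)}}$ and $\lambda_n^4\mu_{\phi^{(n)}}$, for some $\lambda_n>0$. The map $g_{k,n}$ is $1$-Lipschitz from $\w_k^{q_n}$ into this space, and is a local isometry in the interior.

We claim that $\lambda_n$ stays in a compact subset of $(0,\infty)$. Any path from $g_{1,n}(0)$ to $g_{1,n}(w_n)$ crosses the annulus $A=\{1/10<|w|<1/5\}$. So $\lambda_n\Delta_n(A)$ is at most the distance from $0$ to $w_n$ in $\w_1^{q_n}$, which is bounded. In the other direction, the loop $\eta$ passes through $z$, so for large $n$ it meets the unit circle of the new coordinate. A path from $g_{1,n}(w_n)$ to $\eta$ must leave the image of the disc of radius $|w_n|/2$ about $w_n$. So $\lambda_n\Delta_n^*$ is at least the distance in $\w_1^{q_n}$ from $w_n$ to the boundary of this disc, which has a positive limit. This proves the claim.

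For each $\delta>0$ there are finitely many rational annuli $A\Subset\C^*$ such that every path of spherical diameter at least $\delta$ crosses one of them. The quantities $\lambda_n\Delta_n(A)$ are bounded below, and the metrics of $\w_k^{q_n}$ converge locally uniformly. Hence the $g_{k,n}$ are asymptotically equicontinuous on compact subsets of $\overline\Pi_k$, as maps into $\widehat\C$. Along a further, random, subsequence we have $\lambda_n\to\lambda\in(0,\infty)$ and $g_{k,n}\to g_k$. The maps $g_k:\overline\Pi_k\to\widehat\C$ are continuous, holomorphic in $\Pi_k$, and vanish at $0$. From \eqref{eq:match},
\begin{equation}\label{eq:linear}
g_1(\Gamma_1(t))=g_2(\Gamma_2(ct))\qquad(t\in\R).
\end{equation}

The map $g_1$ is not constant, since it does not vanish at $\lim w_n$. By the reflection principle, it cannot vanish on all of $\R$. So \eqref{eq:linear} shows that $c>0$ and that $g_2$ is not constant either. By Hurwitz's theorem the $g_k$ are injective on $\Pi_k$ and have disjoint images. Passing to the limit in the measures, $g_k$ maps $\mu_k$ to $\lambda^4\mu_{\phi_\infty}$ on $g_k(\Pi_k)\cap\C^*$.

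\medskip\noindent\emph{Step 3: identification of the limit.}
Dilate $\w_1$ by $\sqrt c$, which multiplies its boundary lengths by $c$. Under $P_0$, given $c$, we still have two independent half-planes. Weld them as in (Q4). This gives a field $\tilde\phi$, a curve $\tilde\eta$, and conformal maps $\tilde f_k$ from $\Pi_k$ onto the sides $V_k$ of $\tilde\eta$, with $\tilde f_1(\Gamma_1(t))=\tilde f_2(\Gamma_2(ct))$. The law of $(\tilde\phi,\tilde\eta,c)$ is absolutely continuous with respect to a product law whose first two factors are those of (Q4). The map $\tilde f_k$ sends $\mu_k$ to the restriction to $V_k$ of $e^{\gamma f}\mu_{\tilde\phi}$, where
\[
f=-\tfrac2\gamma(\log c)\,\one_{V_1}.
\]

By \eqref{eq:linear}, the maps $g_k\circ\tilde f_k^{-1}$ fit together into a continuous map $\Phi:\C\to\widehat\C$. It is holomorphic by (S2). Being open, and injective off a nowhere dense set, it is injective. So it is a M\"obius map, and it fixes $0$. Off $\tilde\eta$, it maps $e^{\gamma f}\mu_{\tilde\phi}$ to $\lambda^4\mu_{\phi_\infty}$. The first measure is infinite near $\infty$, while the second is locally finite on $\C^*$. Therefore $\Phi(\infty)=\infty$, and $\Phi(w)=bw$ for some $b\in\C^*$.

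\medskip\noindent\emph{Step 4: the contradiction.}
The numbers $b$ and $\lambda$, which we may select measurably, can depend on both fields. We remove this dependence by randomizing. Let $\beta$ and $N$ be a complex and a real Gaussian variable, independent of each other and of everything else. Put $\tilde\beta=\beta/b$ and $\tilde N=N-\frac4\gamma\log\lambda$, and define
\[
\phi'=\phi_\infty(\beta\,\cdot)+Q\log|\beta|+N,\qquad
\tilde\phi'=\tilde\phi(\tilde\beta\,\cdot)+Q\log|\tilde\beta|+\tilde N,\qquad f'=f(\tilde\beta\,\cdot).
\]
Then $\mu_{\phi'}=e^{\gamma f'}\mu_{\tilde\phi'}$ off $\tilde\eta/\tilde\beta$, and $\phi'$ is GFF-like on $\C^*$.

Choose a rational disc $B\Subset\C^*$ such that, with positive probability, $\tilde\beta B$ is contained in the unit disc and meets $\tilde\eta$. Condition on this event. The pair $(\tilde\beta,\tilde N)$ has a conditional density given $(\tilde\phi,\tilde\eta,c)$, and $c\ne1$. So $(\tilde\phi',f')$ satisfies the hypothesis of Lemma \ref{lem:jump} on $B$. In particular $\tilde\phi'$ is GFF-like on $B$, and Lemma \ref{lem:ident} gives $\tilde\phi'+f'=\phi'$ there. Since $\phi'$ is GFF-like, this contradicts Lemma \ref{lem:jump}.
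\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
Let $t$ be uniform on $[0,\ell_1]$, given everything else. Re-root the disks at $\Gamma_1(t)$ and $\Gamma_2(\psi(t))$, and replace $\psi$ by $\psi(t+\cdot)-\psi(t)$. By (B1), the hypotheses still hold. An increasing function has a finite derivative almost everywhere, so Proposition \ref{prop:derivative} shows that $\psi'=1$ almost everywhere. Hence $\psi(t)-\psi(s)\ge t-s$ for all $s<t$. Exchanging the two disks gives the same inequality for $\psi^{-1}$. Thus $\psi$ is the identity and $\ell_1=\ell_2$.

Let $(\tilde X,\tilde\eta)$ be the conformal welding of the two disks. The natural map $\tilde X\to X$ is a homeomorphism. Off $\tilde\eta$ it preserves the volume and, by Lemma \ref{lem:conf}, it is conformal for suitable orientations. By (S2) it is conformal everywhere. We use it to give the two spheres a common embedding in $\widehat\C$, randomized as in (Q2), and we add the same independent Gaussian constant to both fields. After this random dilation the perimeter has a density. So by (a), (b) and \eqref{eq:AHS}, the laws of both spheres are absolutely continuous with respect to $\M$. Both fields are then GFF-like, and their measures agree off the loop. By Lemma \ref{lem:ident} with $f=0$ the fields are equal, and hence so are the two loop-decorated spheres.
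\end{proof}

\section{Local loops and local conformal structures}

To a loop rule $\nu$ we associate the domain rule $\Lambda^\nu$ obtained by summing over the two closed sides of the loop. If $\nu$ is local then so is $\Lambda^\nu$, since a local isometry defined near a closed side of $\eta$ maps it onto a closed side of the image of $\eta$. Under \eqref{eq:moment} the rule $\Lambda^\nu$ is tame: split it according to the dyadic interval containing the volume of the interior $K^\circ$ of $K$. So Theorem \ref{thm:loop} is a special case of the following statement.

\begin{theorem}\label{thm:tame}
The conclusions of Theorem \ref{thm:loop} hold for every local loop rule $\nu$ such that $\Lambda^\nu$ is tame.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:tame}]
Let $\mathbf P$ be $\M(dX)\nu_X(d\eta)$, with the two open sides $H_1,H_2$ of $\eta$ labelled at random. This measure is $\sigma$-finite by tameness. By Proposition \ref{prop:markov} with $m=0$, each $\partial H_k$ is almost everywhere mapped homeomorphically onto $\eta$, and its length measure is finite, has no atoms and has full support. Sample three independent points $\uu$ of $\eta$ from the normalized sum of the two length measures. Let $\D_k=(\widehat H_k,\Gamma_k^{\uu})$, with perimeter $\ell_k$. Then $(X,\eta)$ is a gluing of $\D_1$ and $\D_2$ along a uniquely determined $\psi$. Write $\Psi=(\ell_1,\ell_2,\psi)$.

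We check that this construction is local for $K=\overline{H_2}$. Let $\iota$ be a local isometry defined on $K^{2\delta}$. It preserves the intrinsic metric and the volume of $H_2$. By Lemma \ref{lem:ball}, it also preserves intrinsic distances smaller than $\delta$ between points of $H_1\cap K^\delta$. It therefore induces a bijection of $\partial H_1$ onto the corresponding boundary, which preserves small distances. The length measures are Hausdorff measures by (B2), so $\iota$ preserves both of them. Hence it preserves the law of the marks, as well as $\Psi$ and $\D_2$.

Consequently, for every bounded $G\ge0$, the rule for $(K,\uu)$ weighted by $G(\Psi,\D_2)$ is tame. Proposition \ref{prop:markov} with $m=3$ gives
\[
\mathbf P[G(\Psi,\D_2)F(\D_1)]=\mathbf P\big[G(\Psi,\D_2)\,\PP_{\ell_1}[F]\big].
\]
This holds separately for each summand in the definition of tameness. By \eqref{eq:tails} and \eqref{eq:tame}, each summand gives finite mass to $\{\ell_1>\delta\}$ for all $\delta>0$. So the identity extends by a monotone class argument to all nonnegative functions of $(\Psi,\D_1,\D_2)$. The same applies with the sides exchanged, and thus
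\begin{equation}\label{eq:product}
\mathbf P[G(\Psi,\D_1,\D_2)]=\mathbf P\big[(\PP_{\ell_1}\otimes\PP_{\ell_2})[G(\Psi,\cdot,\cdot)]\big]\qquad\text{for all }G\ge0.
\end{equation}

We may assume that $\mathbf P\ne0$. By \eqref{eq:product}, a probability measure equivalent to $\mathbf P$ satisfies hypothesis (a) of Theorem \ref{thm:glue}, and (b) is clear. So $\mathbf P$-almost everywhere $\ell_1=\ell_2$, and $(X,\eta)$ is the conformal welding of $\D_1$ and $\D_2$. Using \eqref{eq:product} once more, the law of $(X,\eta)$ is $\int\mathbf W_\ell\,\rho(d\ell)$, where $\rho$ is the law of $\ell_1$.

Suppose now that $\nu$ is invariant under dilations. The image of $\rho$ under $\ell\mapsto\lambda^2\ell$ is then $\lambda^{10}\rho$, so $\ell^5\rho(d\ell)$ is an invariant measure on the multiplicative group $(0,\infty)$. It is a countable sum of finite measures, so Fubini's theorem shows that it equals $C\,d\ell/\ell$ for some $C\in[0,\infty]$. The value $C=\infty$ is excluded because $\M(dX)\nu_X(d\eta)$ is $\sigma$-finite. Comparison with \eqref{eq:AHS} completes the proof.
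\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:conf}]
Let $\nu_X$ be Werner's measure on $X$ for the structure $J_X$. By (S1) and hypotheses (i) and (ii), this loop rule is local and invariant under dilations. We have no estimates on $J$ with which to check \eqref{eq:moment}, but conformal invariance gives tameness directly.

Let $K$ be a closed Jordan domain and let $x\in K^\circ$. If $B(x,1/j)\subset K^\circ$, let $B_j$ be the simply connected domain obtained by filling in this ball inside $K^\circ$. Define
\[
g(K)=\int_{K^\circ}\Vol(dx)\sum_{j\ge1}2^{-j}\,\one_{\{B(x,1/j)\subset K^\circ\}}\frac{\CR(x,B_j)}{\CR(x,K^\circ)},
\]
where the ratio is computed in any chart of $J_X$. Then $0<g<\infty$, and by (ii) $g$ is preserved by local isometries defined near $K$.

By \eqref{eq:werner}, under $W$ restricted to loops surrounding $0$, the law of $\log\max_{w\in\eta}|w|$ is Lebesgue measure. By scale invariance, the same is true of the logarithm of the conformal radius seen from $0$. Fix $x,y\in X$ and use a chart sending them to $0$ and $\infty$. For $y\notin K$, the set $B_j$ depends only on $x,y,j$. Hence each term of the sum, integrated over the loops that separate $x$ from $y$, contributes at most $2^{-j}\int_0^\infty e^{-t}dt$. Integrating over $x$ and $y$ gives
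\[
\int\Lambda_X^\nu(dK)\,g(K)\Vol(X\setminus K)\le\Vol(X)^2 .
\]
Since $\Vol^2\one_{\{\Vol>a\}}$ is $\M$-integrable, each of the local rules $\one_{\{2^i\le g<2^{i+1}\}}\Lambda^\nu$, $i\in\mathbb Z$, satisfies \eqref{eq:tame}. So $\Lambda^\nu$ is tame. Theorem \ref{thm:tame} now gives $\nu_X=C\,W_X$ for almost every $X$, with $0<C<\infty$.

Fix such an $X$. Let $\Theta$ be the homeomorphism of $\widehat\C$ that carries a chart of $J_X^*$ to a chart of $J_X$, chosen so that $\Theta(\infty)=\infty$. Then $W(\Theta E)=C\,W(E)$ for every measurable set $E$ of loops. Any two bounded Jordan domains are contained in a third. So by \eqref{eq:werner} there is, for each $z\in\C$, a number $k(z)>0$ such that
\[
\CR(\Theta z,\Theta D)=k(z)\CR(z,D)^C
\]
for all bounded Jordan domains $D\ni z$. By Koebe's theorem and its sharpness, the supremum of $\CR(z,D)$ over those $D$ that omit a given point $w$ is $4|z-w|$. Taking this supremum on both sides, we get
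\[
4\,|\Theta z-\Theta w|=k(z)\,(4|z-w|)^C .
\]
By symmetry in $z$ and $w$, the function $k$ is constant. The triangle inequality for three equally spaced collinear points gives $2^C\le2$, and the same argument for $\Theta^{-1}$ gives $2^{1/C}\le2$. Thus $C=1$ and $\Theta$ is a similarity of the plane. This means that $J_X=J_X^*$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AH} D. R. Adams, L. I. Hedberg, \emph{Function Spaces and Potential Theory}. Springer, 1996.
\bibitem{ABA} L. Addario-Berry, M. Albenque, Convergence of non-bipartite maps via symmetrization of labeled trees. \emph{Ann. H. Lebesgue} 4 (2021).
\bibitem{AlHS} M. Albenque, N. Holden, X. Sun, Scaling limit of triangulations of polygons. \emph{Electron. J. Probab.} 25 (2020).
\bibitem{AHSloop} M. Ang, N. Holden, X. Sun, The SLE loop via conformal welding of quantum disks. \emph{Electron. J. Probab.} 28 (2023).
\bibitem{AHSint} M. Ang, N. Holden, X. Sun, Integrability of SLE via conformal welding of random surfaces. \emph{Comm. Pure Appl. Math.} 77 (2024).
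\bibitem{BSS} N. Berestycki, S. Sheffield, X. Sun, Equivalence of Liouville measure and Gaussian free field. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 59 (2023).
\bibitem{BM} J. Bettinelli, G. Miermont, Compact Brownian surfaces I. Brownian disks. \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{DFGPS} J. Dub\'edat, H. Falconet, E. Gwynne, J. Pfeffer, X. Sun, Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178 (2020).
\bibitem{DMS} B. Duplantier, J. Miller, S. Sheffield, Liouville quantum gravity as a mating of trees. \emph{Ast\'erisque} 427 (2021).
\bibitem{GMhp} E. Gwynne, J. Miller, Scaling limit of the uniform infinite half-plane quadrangulation in the Gromov--Hausdorff--Prokhorov-uniform topology. \emph{Electron. J. Probab.} 22 (2017).
\bibitem{GMglue} E. Gwynne, J. Miller, Metric gluing of Brownian and $\sqrt{8/3}$-Liouville quantum gravity surfaces. \emph{Ann. Probab.} 47 (2019).
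\bibitem{GMloc} E. Gwynne, J. Miller, Local metrics of the Gaussian free field. \emph{Ann. Inst. Fourier} 70 (2020).
\bibitem{GMuniq} E. Gwynne, J. Miller, Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223 (2021).
\bibitem{GMchar} E. Gwynne, J. Miller, Characterizations of SLE$_\kappa$ for $\kappa\in(4,8)$ on Liouville quantum gravity. \emph{Ast\'erisque} 429 (2021).
\bibitem{GMS} E. Gwynne, J. Miller, S. Sheffield, The Tutte embedding of the Poisson--Voronoi tessellation of the Brownian disk converges to $\sqrt{8/3}$-Liouville quantum gravity. \emph{Comm. Math. Phys.} 374 (2020).
\bibitem{HWWM} W. Huang, R. Wang, Y. Wu, D. Meng, Le Gall's metric conjecture for circle packings of uniform simple triangulations. arXiv:2612.01876.
\bibitem{JS} P. W. Jones, S. K. Smirnov, Removability theorems for Sobolev functions and quasiconformal maps. \emph{Ark. Mat.} 38 (2000).
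\bibitem{LG13} J.-F. Le Gall, Uniqueness and universality of the Brownian map. \emph{Ann. Probab.} 41 (2013).
\bibitem{LGdisk} J.-F. Le Gall, Brownian disks and the Brownian snake. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 55 (2019).
\bibitem{LGpoint} J.-F. Le Gall, The Brownian disk viewed from a boundary point. \emph{Ann. Inst. H. Poincar\'e Probab. Stat.} 58 (2022).
\bibitem{LGvol} J.-F. Le Gall, The volume measure of the Brownian sphere is a Hausdorff measure. \emph{Electron. J. Probab.} 27 (2022).
\bibitem{LGR} J.-F. Le Gall, A. Riera, Spatial Markov property in Brownian disks. arXiv:2302.01138.
\bibitem{MD} A. Metz-Donnadieu, The Hausdorff measure of the boundary of the Brownian disk. arXiv preprint, November 2024.
\bibitem{Mie} G. Miermont, The Brownian map is the scaling limit of uniform random plane quadrangulations. \emph{Acta Math.} 210 (2013).
\bibitem{MS} J. Miller, S. Sheffield, Liouville quantum gravity and the Brownian map I, II, III. \emph{Invent. Math.} 219 (2020); \emph{Ann. Probab.} 49 (2021); \emph{Probab. Theory Related Fields} 179 (2021).
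\bibitem{MT} J. Miller, Y. Tian, Quasisymmetric rigidity of the Brownian sphere. arXiv:2606.10973.
\bibitem{MR} M. Mourichoux, A. Riera, Scaling limits for peeling explorations of the Brownian half-plane. arXiv:2610.28445.
\bibitem{RS} S. Rohde, O. Schramm, Basic properties of SLE. \emph{Ann. of Math.} 161 (2005).
\bibitem{SS} O. Schramm, S. Sheffield, A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157 (2013).
\bibitem{She} S. Sheffield, Conformal weldings of random surfaces: SLE and the quantum gravity zipper. \emph{Ann. Probab.} 44 (2016).
\bibitem{W} W. Werner, The conformally invariant measure on self-avoiding loops. \emph{J. Amer. Math. Soc.} 21 (2008).
\end{thebibliography}

\end{document}
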